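\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zq}{\mathcal{Z}_q}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Ah}{\widehat{\mathsf{A}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
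\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the dimension conjectures for multiple $q$-zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the weight $k$ part of the algebra of multiple $q$-zeta values has dimension at least $C\cdot 1.76^k$. The conjecture of Bachmann and K\"uhn predicts the rate $1.766\ldots$. The bound comes from a structure theorem for a Lie algebra which acts on these $q$-series. The centralizer of its element of weight one is, modulo that element, the Grothendieck--Teichm\"uller Lie algebra. The ideal generated by the element is free on the module induced from the centralizer. This gives an exact formula for the Hilbert series of the algebra in terms of that of a subalgebra containing Okounkov's $q$-zeta values. In particular, Okounkov's dimension conjecture implies the lower bound in the Bachmann--K\"uhn conjecture in every weight.
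\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The algebra $\Zq\subset\Q[[q]]$ of multiple $q$-zeta values is spanned by the bi-brackets
\[
\bi{k_1,\ldots,k_r}{l_1,\ldots,l_r}=\sum_{\substack{m_1>\cdots>m_r>0\\ n_1,\ldots,n_r>0}}\ \prod_{i=1}^r\frac{m_i^{l_i}}{l_i!}\,\frac{n_i^{k_i-1}}{(k_i-1)!}\,q^{m_in_i},\qquad r\ge0,\ k_i\ge1,\ l_i\ge0 .
\]
It is filtered by the weight $\sum(k_i+l_i)$. If all $l_i$ vanish, one writes $[k_1,\ldots,k_r]$ and speaks of a bracket. In this article we are concerned with the linear independence of these series, that is, with lower bounds for
\[
H(x)=\sum_{k\ge0}\dim_\Q\big(\gr_k\Zq\big)\,x^k .
\]

\textbf{The dimension conjectures.} The brackets with all $k_i\ge2$ span a subalgebra $\Zq^O$, which was introduced by Okounkov. Let $H^O(x)$ be the corresponding Hilbert series. Okounkov \cite{Oko14} conjectured
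\begin{equation}\label{eq:O}\tag{O}
H^O(x)\overset{?}{=}\frac1{1-x^2-x^3-x^4-x^5+x^8+x^9+x^{10}+x^{11}+x^{12}},
\end{equation}
and Bachmann and K\"uhn \cite[Conj.~1.3]{BK20} conjectured
\begin{equation}\label{eq:BK}\tag{BK}
H(x)\overset{?}{=}\frac1{1-x-x^2-x^3+x^6+x^7+x^8+x^9}.
\end{equation}
The exponential growth rates of the coefficients are $1.479\ldots$ and $1.766\ldots$ respectively. In \cite{BK20} the lower bound in \eqref{eq:BK} is verified by computer up to weight $15$. The two formulas are also compared there. They suggest that the Lie algebra behind $\Zq$ arises from the one behind $\Zq^O$ by adding a generator of weight one and one relation for each Eisenstein series, together with their derivatives.

\textbf{Lie algebras.} Burmester and K\"uhn \cite{BuK25} proposed a post-Lie structure for the uri bracket, with the aim of a Hopf algebra structure on $\Zq$ modulo quasi-modular forms and of an analogue of Brown's theorem \cite{Bro12}. For the formal version of $\Zq$, the Lie algebra has since been obtained by Bachmann and Kawamura \cite{BKaw26}, see also \cite{BKS26}, and the coproduct by Bachmann and Burmester \cite{BB26}. The formal algebra surjects onto $\gr\Zq$, so these results do not bound $H(x)$ from below. For that, one needs operators on the $q$-series themselves, such as the $\mathfrak{sl}_2$-action on $\gr\Zq^O$ of Bachmann and Kanno \cite{BKan26}.

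We now describe our results, section by section.

Section \ref{sec:kurosh} contains a general freeness theorem for ideals in Lie algebras which act on a free Lie algebra.

In Section \ref{sec:action} we study the transformation $\tau\mapsto-1/\tau$, where $q=e^{2\pi i\tau}$. It produces a graded Lie algebra $\g$ of derivations of $R=\gr\Zq\otimes\C$, whose invariants are the modular forms. The weight one part of $\g$ is spanned by a single element $\sigma$.

In Section \ref{sec:centralizer} we compute the centralizer of $\sigma$.

\medskip
\noindent{\bf Theorem \ref{thm:centralizer}} \textit{The centralizer of $\sigma$ in $\g$ is $\C\sigma\oplus\m$, where $\m$ is isomorphic to the Grothendieck--Teichm\"uller Lie algebra $\grt$.}
\medskip

In Section \ref{sec:dimensions} we combine these results. Let $\n\subset\g$ be the ideal generated by $\sigma$ and put $\h=\g/\n$. The algebra $R^\n$ of $\n$-invariants contains $\gr\Zq^O$. We denote its Hilbert series by $H^\n(x)$.

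\medskip
\noindent{\bf Theorem \ref{thm:main}} \textit{The Lie algebra $\n$ is free, and $\n/[\n,\n]\cong\U(\h)\otimes_{\U(\m)}\C\sigma$. We have}
\[
\frac1{H(x)}=\frac1{H^\n(x)}-x(1+x^2)(1-x^6)(1-x^2-x^3).
\]

The polynomial on the right is exactly the difference of the denominators in \eqref{eq:O} and \eqref{eq:BK}. Moreover, $\g$ has one more generator than $\h$, and one more relation in each even weight $\ge4$ (Corollary \ref{cor:homology}), as predicted by the comparison in \cite{BK20}.

\medskip
\noindent{\bf Theorem \ref{thm:comparison}} \textit{Conjecture \eqref{eq:BK} holds if and only if $H^\n(x)$ equals the right hand side of \eqref{eq:O}. Conjecture \eqref{eq:O} implies that the right hand side of \eqref{eq:BK} is a lower bound for $H(x)$ in every weight, with equality in all weights if and only if $R^\n=\gr\Zq^O\otimes\C$.}
\medskip

Finally, Theorem \ref{thm:main} turns a rather crude estimate for $\h$ into an unconditional lower bound. Its exponential rate is within $0.4\%$ of the conjectured one.

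\medskip
\noindent{\bf Theorem \ref{thm:growth}} \textit{There is a constant $C>0$ such that $\dim_\Q\gr_k\Zq\ge C\cdot1.76^k$ for all $k\ge0$.}
\medskip

These results stop short of a proof of \eqref{eq:BK}: we prove neither \eqref{eq:O} nor the equality $R^\n=\gr\Zq^O\otimes\C$.

\textbf{Results from the literature.} Apart from standard facts, we use four theorems.
\begin{itemize}
\item[(T1)] The brackets span $\Zq$ (Hirose, Maesaka and Watanabe \cite{HMW26}).
\item[(T2)] A homogeneous Lie polynomial of degree $\ge3$ which satisfies the pentagon equation \eqref{eq:pentagon} lies in $\grt$ (Furusho \cite[Thm.~3]{Fur10}).
\item[(T3)] The motivic multiple zeta values with indices in $\{2,3\}$ form a basis of all motivic multiple zeta values, and the motivic Lie algebra embeds into $\grt$ (Brown \cite{Bro12}).
\item[(T4)] The Lie algebra $\grt$ is free on one generator in each odd weight $\ge3$, hence equal to the motivic Lie algebra. This is the Deligne--Drinfeld conjecture, proved in \cite{OAI26}, see also \cite{Wil26} and \cite{Hir26b}.
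\end{itemize}

\section{A freeness theorem for ideals}\label{sec:kurosh}

By Kurosh's theorem, a subgroup of a free group which is generated by conjugates of a letter $a$ has a basis consisting of one such conjugate from each of its own conjugacy classes. For pro-$p$ groups see \cite{Har87} and \cite{Mel90}. We need an analogue for Lie algebras, and we adapt the homological argument known from that setting. In this section all Lie algebras are complex and positively graded, with finite dimensional homogeneous parts, and all maps are graded.

\begin{Notation}\label{not:kurosh}
Let $\f$ be the free Lie algebra on an alphabet containing the letter $a$. Let $\g$ be a Lie algebra acting on $\f$ by derivations $d_\xi$, such that $d_\xi a\in[\f,a]$ for all $\xi\in\g$. Let $\n\subset\g$ be the ideal generated by an element $\sigma$. We assume that there is a $\g$-equivariant embedding of Lie algebras $j\colon\n\to\f$ with
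\[
j(\sigma)=a,\qquad d_\xi=\ad j(\xi)\quad\text{for }\xi\in\n .
\]
Let $\z$ be the centralizer of $\sigma$, and let $\m$ be its image in $\h=\g/\n$.
\end{Notation}

\begin{Theorem}\label{thm:kurosh}
The Lie algebra $\n$ is free, and the natural map
\[
\U(\h)\otimes_{\U(\m)}\C\sigma\longrightarrow\n/[\n,\n]
\]
is an isomorphism of $\h$-modules.
\end{Theorem}

\begin{proof}
The map is surjective by the definition of $\n$. The Lie algebra $\n$ is free by the Shirshov--Witt theorem \cite[Thm.~2.5]{Reu93}. It therefore suffices to embed the left hand side into $H_1(\n,\C)=\n/[\n,\n]$ as a graded vector space.

Write $d_\xi a=[\kappa_\xi,a]$. The element $\kappa_\xi\in\f$ is unique modulo $\C a$, and
\[
\kappa_{[\xi,\eta]}\equiv d_\xi\kappa_\eta-d_\eta\kappa_\xi+[\kappa_\eta,\kappa_\xi]\pmod{\C a}.
\]
The operator $u\mapsto d_\xi u+u\kappa_\xi$ on $\U(\f)$ commutes with right multiplication by $a$. These operators thus define an action of $\g$ by coderivations on the coalgebra
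\[
\mathsf Q=\U(\f)/\U(\f)a .
\]
An element $\xi\in\n$ acts by left multiplication with $j(\xi)$. An element $\xi\in\g$ annihilates $\one\in\mathsf Q$ if and only if $\kappa_\xi\in\C a$, that is, if and only if $\xi\in\z$. We obtain a morphism of $\g$-modules and of connected graded coalgebras
\[
\mathsf P=\U(\g)\otimes_{\U(\z)}\C\longrightarrow\mathsf Q .
\]
It is injective on the space $\g/\z$ of primitive elements, hence it is injective.

Since $\n$ is free, we have $H_2(\n,\mathsf Q/\mathsf P)=0$. So $H_1(\n,\mathsf P)\to H_1(\n,\mathsf Q)$ is injective. The kernel of the counit $\mathsf Q\to\C$ is the free $\U(\f)$-module on the letters other than $a$. It is therefore free over $\U(\n)$, and $H_1(\n,\mathsf Q)\to H_1(\n,\C)$ is injective as well. By change of rings,
\[
H_1(\n,\mathsf P)=\Tor_1^{\U(\g)}\big(\U(\h),\mathsf P\big)=\Tor_1^{\U(\z)}\big(\U(\h),\C\big).
\]
The centralizer of $a$ in $\f$ is $\C a$, so $\z\cap\n=\C\sigma$. This central ideal of $\z$ acts trivially on $\U(\h)$, and $\U(\h)$ is free over $\U(\m)$. Hence the last space is $\U(\h)\otimes_{\U(\m)}\C\sigma$.
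\end{proof}

\section{A Lie algebra acting on multiple $q$-zeta values}\label{sec:action}

In this section we construct the Lie algebra $\g$ and show that it satisfies the assumptions of Notation \ref{not:kurosh}. In depth one, the transformation formula below goes back to the period functions of Eisenstein series of Lewis--Zagier \cite{LZ01} and Bettin--Conrey \cite{BC13}. The function $F$ is a non-commutative version of Faddeev's quantum dilogarithm \cite{Fad95}.

\subsection{The generating series}

As in \cite{BuK25}, let $V=\{v_0,v_1,v_2,\ldots\}$, where $v_0$ has weight $1$ and $v_k$ has weight $k$ for $k\ge1$.

\begin{Notation}
We put $\A=\C\langle V\rangle$ and write $\Ah$ for its completion. The derivation $W$ multiplies a word by its weight. The \emph{depth} of a word is its number of letters different from $v_0$, and $(u\mid w)$ is the coefficient of the word $w$ in $u$. We identify $\A^\circ=\C\langle v_1,v_2,\ldots\rangle$ with $\A/(v_0)$ and mark the reduction of elements and operators by ${}^\circ$. Finally, $\e(z)=e^{2\pi iz}$ and $t=-2\pi iz$.
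\end{Notation}

Let $E_k(s)=\sum_{n\ge1}\frac{n^{k-1}}{(k-1)!}s^n$. The functions $E_1,\ldots,E_k$ form a basis of the rational functions which vanish at $0$, are finite at $\infty$, and have at most a pole of order $k$ at $1$ and no other poles. We have $E_k(e^{-t})=t^{-k}+O(1)$, $E_1(\infty)=-1$, and $E_k(\infty)=0$ for $k\ge2$. Put
\[
A(s)=1+\sum_{k\ge1}v_kE_k(s),\qquad B(z)=A(\e(z))\,e^{-v_0},\qquad A_0=1+\sum_{k\ge1}v_kt^{-k},
\]
and define $\ell=v_0+v_1+\cdots\in\Ah$ by $e^{-\ell}=B(-i\infty)=(1-v_1)e^{-v_0}$. For $q=\e(\tau)$, the generating series of the bi-brackets is
\begin{align*}
\Psi(\tau)&=\lim_{M\to\infty}e^{Mv_0}\,A(q^M)e^{-v_0}\cdots A(q^2)e^{-v_0}A(q)e^{-v_0}\\
&=\sum\bi{k_1,\ldots,k_r}{l_1,\ldots,l_r}\ad(v_0)^{l_1}(v_{k_1})\cdots\ad(v_0)^{l_r}(v_{k_r}).
\end{align*}
The identity $\sum m_in_i=\sum(m_i-m_{i+1})(n_1+\cdots+n_i)$, where $m_{r+1}=0$, gives the partition relation
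\begin{equation}\label{eq:swap}
(\Psi\mid v_{k_1}\cdots v_{k_r})=(-1)^{k_1+\cdots+k_r-r}\big(\Psi\mid v_1v_0^{k_r-1}\cdots v_1v_0^{k_1-1}\big).
\end{equation}

There is a unique continuous coproduct $\Delta$ on $\Ah$ for which $v_0$ is primitive and $A(s)$ is grouplike. The series $\Psi(\tau)$ is grouplike for it. The associated graded coproduct $\Delta_*$ makes $v_0$ primitive and $A_0$ grouplike. In particular $\A^\circ=\U(\f)$, where $\f$ is the free Lie algebra on the coefficients $v_1,\ v_2-\frac12v_1^2,\ldots$ of $\log A_0$.

By a \emph{form} on $\Ah$ we mean a finite linear combination of the maps $(-\mid w)$. Let $Z\subset\Ah$ be the common kernel of the forms which vanish on all $\Psi(\tau)$. Then $\Zq\otimes\C$ is the space of restrictions of forms to $Z$. The graded dual $R^\vee$ of $R=\gr\Zq\otimes\C$ is spanned by the lowest weight terms of the elements of $Z$. It is a subcoalgebra of $(\A,\Delta_*)$, and its elements satisfy \eqref{eq:swap}.

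\subsection{The modular transformation}

Let $\re\tau>0$. By Lemma \ref{lem:difference} in the appendix, the equation
\begin{equation}\label{eq:difference}
F(z-\tau)=F(z)B(z)
\end{equation}
has a distinguished solution $F=F_\tau$. It is holomorphic for $-\re\tau<\re z<1$ and asymptotic to $e^{zv_0/\tau}$ as $\im z\to\infty$. The function
\begin{equation}\label{eq:dual}
\widetilde B(z)=F(z)F(z+1)^{-1}=F(z)B(z)F(z+1-\tau)^{-1}
\end{equation}
has period $\tau$. The first expression is holomorphic for $-\re\tau<\re z<0$, and the second shows that $0$ is the only pole on the imaginary axis. The function tends to $e^{-v_0/\tau}$ as $\im z\to\infty$. It has polynomial growth as $\im z\to-\infty$, hence a limit there. So there is a unique continuous automorphism $\theta_\tau$ of $\Ah$ with
\[
\theta_\tau(v_0)=v_0/\tau,\qquad\theta_\tau\big(B(z/\tau)\big)=\widetilde B(z).
\]
Comparing polar parts in \eqref{eq:dual} gives $\theta_\tau(v_k)=\tau^{-k}v_k+(\text{higher weight})$.

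\begin{Proposition}\label{prop:modular}
Put $S_\tau u=\theta_\tau(u)F_\tau(0)$ for $u\in\Ah$.
\begin{itemize}
\item[(i)] If $\re\tau>0$ and $\im\tau>0$, then $\Psi(\tau)=S_\tau\Psi(-1/\tau)$.
\item[(ii)] We have $S_\tau Z=Z$ whenever $\re\tau>0$.
\end{itemize}
\end{Proposition}

\begin{proof}
(i) Let $P_\tau(z)$ be the product defining $\Psi(\tau)$, with $A(q^m\e(z))$ in place of $A(q^m)$. It is the unique $1$-periodic solution of $P_\tau(z-\tau)=e^{v_0}P_\tau(z)B(z)$ which tends to $1$ at $i\infty$. The function $Q(z)=e^{zv_0/\tau}P_\tau(z)F(z)^{-1}$ has period $\tau$, tends to $1$ as $\im z\to\infty$ in vertical strips, and satisfies
\[
Q(z+1)=e^{v_0/\tau}Q(z)\widetilde B(z).
\]
Hence $Q(\tau z)=\theta_\tau(P_{-1/\tau}(z))$. Now put $z=0$.

(ii) By \eqref{eq:dual} and Lemma \ref{lem:difference}~(iii), the matrix coefficients of $S_\tau$ grow at most polynomially for $\re\tau\ge1$. The same holds for $S_\tau^{-1}$, since $S_\tau$ is triangular with diagonal $\tau^{-W}$. Let $r$ be a form vanishing on $Z$, and let $\im\tau_0>0$. By (i) and the periodicity of $\Psi$, the function $\tau\mapsto r(S_\tau^{-1}\Psi(\tau_0))$ vanishes at $\tau_0+n$ for all large integers $n$. By Carlson's theorem it vanishes identically. Thus $S_\tau^{-1}Z\subset Z$, and triangularity gives equality.
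\end{proof}

\subsection{The Lie algebra}

The operators $\xi_\tau=-\tau\frac{dS_\tau}{d\tau}S_\tau^{-1}$ preserve $Z$, and $\xi_\tau-W$ raises the weight. We write $W'$ for the operator $\xi_\tau$ at $\tau=1$.

\begin{Definition}
Let $\mathfrak G$ be the Lie algebra generated by all $\xi_\tau$, and let $\mathfrak G_+$ be its ideal of operators which raise the weight. We define $\g=\bigoplus_{n\ge1}\g_n$ to be the span of the lowest homogeneous components of the elements of $\mathfrak G_+$.
\end{Definition}

Thus $\g$ is a graded Lie algebra of operators on $\A$ which preserves $R^\vee$. Let $\partial$ be the derivation with $\partial v_0=\partial v_1=0$ and $\partial v_k=(k-1)v_{k-1}$ for $k\ge2$.

\begin{Proposition}\label{prop:shape}
Each $\xi\in\g_n$ has the form $\xi u=du+uc$, where $d$ is a derivation and $c=\xi\one\in R^\vee$. There is a scalar $\mu$, which is zero unless $n=2$, such that the following holds.
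\begin{itemize}
\item[(a)] The element $c$ is primitive, $d$ is a coderivation for $\Delta_*$, and $dv_0=0$.
\item[(b)] We have $dv_1=[\kappa,v_0+v_1]$ for a primitive element $\kappa$.
\item[(c)] We have $[\partial,d]=\mu\ad(v_0)$.
\item[(d)] We have $dA_0=pA_0-A_0p'$, where $p=e^{-t\partial}c+\mu tv_0$ and $p'\in\Ah[[t]]$.
\end{itemize}
\end{Proposition}

\begin{proof}
Put $\mathcal D=\partial_t+\partial$, so that $\mathcal DB=0$, and let $L_w$ denote left multiplication by $w$. Consider operators on $\Ah[[t]]$ of the form
\[
\widetilde\xi u=\widetilde du+up,\qquad\widetilde d=d+\nu t\partial_t,
\]
where $\nu\in\C$, $p\in\Ah[[t]]$, and $d$ is a derivation of $\Ah$ such that $d-\nu W$ raises the weight. We impose the following conditions, in which $\mu$ is some scalar and $\kappa$ some primitive element.
\begin{itemize}
\item[(a$'$)] The series $p$ is primitive, $d$ is a coderivation for $\Delta$, and $dv_0=\nu v_0$.
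\item[(b$'$)] $d\ell=\nu\ell+[\kappa,\ell]$.
\item[(c$'$)] $[\mathcal D,\widetilde\xi]=\nu\mathcal D+\mu L_{v_0}$.
\item[(d$'$)] $\widetilde dB\in pB+B\,\Ah[[t]]$.
\end{itemize}
The commutator of two such operators has $\nu=0$ and $p=\widetilde d_1p_2-\widetilde d_2p_1+[p_2,p_1]$, and it again satisfies the four conditions. For (c$'$) this follows from the Jacobi identity and $[\widetilde\xi,L_{v_0}]=\nu L_{v_0}$. For the others it follows by applying the two derivations in turn.

Put $\Theta u=\theta_\tau(u(t/\tau))$ and $\widetilde S_\tau u=\Theta(u)F$. We claim that $-\tau\frac{d\widetilde S_\tau}{d\tau}\widetilde S_\tau^{-1}$, which induces $\xi_\tau$ at $t=0$, satisfies the conditions with $\nu=1$. Each of them is the $\tau$-derivative of an identity for $\widetilde S_\tau$.

By Lemma \ref{lem:difference}~(ii) we have $\Delta F=F\otimes F$. So $\widetilde B$ is grouplike and $\theta_\tau$ is compatible with $\Delta$, which gives (a$'$). Similarly, $F=KF_-$ with a grouplike constant $K$. Letting $\im z\to-\infty$ in \eqref{eq:dual}, we get $\theta_\tau(\ell)=\tau^{-1}K\ell K^{-1}$, which gives (b$'$). Since $\mathcal DF$ also solves \eqref{eq:difference}, the behaviour at $i\infty$ shows $\mathcal DF=\beta v_0F$ with $\beta=-1/(2\pi i\tau)$. Hence $\mathcal D\widetilde B=\beta[v_0,\widetilde B]$. It follows that
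\[
\mathcal D\Theta=\tau^{-1}\Theta\mathcal D+\beta\ad(v_0)\Theta,
\]
because both sides are derivations along $\Theta$ which agree on $t$, $v_0$ and $B$. Thus $\mathcal D\widetilde S_\tau=\tau^{-1}\widetilde S_\tau\mathcal D+\beta L_{v_0}\widetilde S_\tau$, which gives (c$'$). Finally, $\Theta B\in FB\,\Ah[[t]]^\times$ by \eqref{eq:dual}, which gives (d$'$).

So every element of $\mathfrak G_+$ comes from an operator as above with $\nu=0$. For it, (c$'$) says that $[\partial,d]=\mu\ad(v_0)$ and $\mathcal Dp=\mu v_0$. The latter means $p=e^{-t\partial}p(0)+\mu tv_0$. Now give $t$ the weight $1$. Then $A_0$ is the lowest component of $B$, and (a)--(d) are the lowest components of (a$'$)--(d$'$). For (b), note that a lowest term of $\kappa$ of weight less than $n$ is primitive and commutes with $v_0+v_1$. It is then a multiple of $v_0+v_1$, and we remove it by subtracting a multiple of $\ell$.
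\end{proof}

Condition (d) plays the role which the uri product has in \cite{BuK25} and \cite{BB26}. Written as
\begin{equation}\label{eq:recursion}
\sum_{k\ge1}(dv_k)t^{-k}+p'=p+p(A_0-1)-(A_0-1)p',
\end{equation}
it determines the elements $dv_k$ and $p'$ linearly from $p$, by induction on the depth. In particular $d^\circ$ is determined by $c^\circ$ and raises the depth. Hence
\begin{equation}\label{eq:depthone}
(\xi u\mid v_k)=(u\mid\one)(c\mid v_k),\qquad k\ge1 .
\end{equation}

The operator $W'$ preserves the weight filtration on the space of forms and acts by $k$ on its $k$-th graded piece. So its eigenspaces split this filtration, and they also split the filtration of $\Zq\otimes\C$. In the same way, the eigenspaces of $\ad W'$ split the filtration of the completion of $\mathfrak G_+$. These splittings identify the action of that completion on $\Zq\otimes\C$ with the action of the completion of $\g$ on $R$.

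By (a$'$) and (b$'$), the closed ideals $(v_0)$ and $(v_0,v_1)$ are stable under $\mathfrak G$. The forms vanishing on them give the span of the brackets and $\Zq^O$ respectively. Taking eigenspaces of $W'$, we see from (T1) that the brackets of weight $\le k$ span $\Fil_k\Zq$. We also see that $R^O=\gr\Zq^O\otimes\C$ is a $\g$-stable subalgebra of $R$.

\begin{Lemma}\label{lem:faithful}
The projections of $R^\vee$ to $\A/(v_0)$ and to $\A/(v_2,v_3,\ldots)$ are injective. The map $\g\to\f$, $\xi\mapsto c^\circ$, is injective.
\end{Lemma}

\begin{proof}
The first projection is injective by the preceding discussion, and the second one then by \eqref{eq:swap}. Let $c^\circ=0$. Then $c=0$, and by \eqref{eq:recursion} it remains to show $\mu=0$. We have $d^\circ=0$, so (b) gives $(\kappa\mid v_2)=0$ and therefore $(dv_1\mid v_0v_2)=0$. By \eqref{eq:recursion} this coefficient is $\mu$.
\end{proof}

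\subsection{Invariants and the element of weight one}

Let $\mathcal M=\C[G_4,G_6]\subset\Zq^O\otimes\C$ be the algebra of modular forms for $\operatorname{SL}_2(\mathbb Z)$. Let $\mathfrak e$ be the image of $\g$ in the endomorphisms of $\A/(v_0,v_1)$.

\begin{Proposition}\label{prop:torsor}
The $\g$-invariants of $R$ are the modular forms, with their usual weight. There are isomorphisms
\[
R\cong\mathcal M\otimes\U(\g)^\vee,\qquad R^O\cong\mathcal M\otimes\U(\mathfrak e)^\vee
\]
of graded $\mathcal M$-modules and $\g$-modules. Every primitive element of $R^\vee$ which vanishes on $\mathcal M$ is of the form $\xi\one$ with $\xi\in\g$.
\end{Proposition}

\begin{proof}
Let $f=r(\Psi)$ for a form $r$. Then $f$ is an invariant of weight $k$ if and only if $r\xi_\tau=kr$ on $Z$ for all $\tau$. In this case $rS_\tau=\tau^{-k}rS_1$ on $Z$. By Proposition \ref{prop:modular} we get $f(\tau)=\tau^{-k}f_1(-1/\tau)$ with the $q$-series $f_1=r(S_1\Psi)$. So $f$ is invariant in weight $k$ under $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and it is a modular form. Conversely, let $f$ be modular of weight $k$. Then $r(S_\tau^{-1}\Psi(\tau_0))-\tau^kf(\tau_0)$ vanishes at the points $\tau=\tau_0+n$, hence everywhere. So $rS_\tau=\tau^{-k}r$ on $Z$.

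By Proposition \ref{prop:shape}~(a), $R$ is a comodule algebra over $\U(\g)^\vee$. The coalgebra morphism $\U(\g)\to R^\vee$, $u\mapsto u\one$, is injective on $\g$ by Lemma \ref{lem:faithful}, hence injective. The first isomorphism now follows from \cite[Thm.~4.7]{MM65}. It shows that $R/\mathcal M_+R=\U(\g)^\vee$, which gives the last claim. The same argument applies to $R^O$, since by \eqref{eq:recursion} an element of $\mathfrak e$ is determined by its value at $\one$.
\end{proof}

The classes of $[1]$ and $[2]$ in $R$ are nonzero, and there are no modular forms of weight $1$ or $2$. By \eqref{eq:depthone} and Lemma \ref{lem:faithful}, the spaces $\g_1$ and $\g_2$ are therefore one-dimensional.

\begin{Definition}
We let $\sigma\in\g_1$ be the element with $c=v_1$, and $\sigma_2\in\g_2$ the element with $c^\circ=v_2-\frac12v_1^2$.
\end{Definition}

By \eqref{eq:recursion}, the derivation of $\sigma$ is given by $d_\sigma v_0=0$ and $d_\sigma v_k=[v_1,v_k]$ for $k\ge1$. Hence $\sigma^\circ=L_{v_1}$. For all $\xi\in\g$ and $w\in\f$ we have
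\begin{equation}\label{eq:inner}
[\xi^\circ,L_w]=L_{d^\circ w},\qquad d^\circ w\in\f .
\end{equation}
So each element of the ideal $\n$ generated by $\sigma$ acts on $\A^\circ$ as $L_w$ for some $w\in\f$, and its derivation on $\A^\circ$ is $\ad w$. Together with Proposition \ref{prop:shape}~(b) and Lemma \ref{lem:faithful}, this proves the following.

\begin{Corollary}\label{cor:assumptions}
The action $\xi\mapsto d^\circ$ of $\g$ on $\f$ satisfies the assumptions of Notation \ref{not:kurosh}, with $a=v_1$ and $j(\xi)=c^\circ$.
\end{Corollary}

\section{The centralizer}\label{sec:centralizer}

Let $\z$ be the centralizer of $\sigma$ in $\g$. For $\sigma_2$ we have $p^\circ=c^\circ-tv_1$, and \eqref{eq:recursion} gives $d^\circ v_1=2[v_2,v_1]$. So $\sigma_2\notin\z$ by \eqref{eq:inner}, and $\z=\C\sigma\oplus\m$, where $\m$ lives in weights $\ge3$. In this section we identify $\m$ with $\grt$.

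\subsection{Split elements}

\begin{Definition}
An element $c\in\A$ is \emph{split} if $\varphi=c-c^\circ$ lies in $\C\langle v_0,v_1\rangle$.
\end{Definition}

If $c$ is split and primitive, then $\varphi$ is primitive, so it is a Lie polynomial in $v_0,v_1$.

\begin{Lemma}\label{lem:split}
Let $\xi\in\g_n$ with $n\ge3$. Then $\xi\in\m$ if and only if $c=\xi\one$ is split. In this case $dv_1=[\varphi,v_1]$, and
\begin{equation}\label{eq:tensor}
\xi(uw)=(du+u\varphi)\,w+u\,\xi^\circ w\qquad\text{for }u\in\C\langle v_0,v_1\rangle,\ w\in\A^\circ .
\end{equation}
\end{Lemma}

\begin{proof}
For $I\subset V\setminus\{v_1\}$, let $\varepsilon_I$ be the derivation which sends $v\in I$ to $[v_1,v]$ and all other letters to $0$. Its kernel is spanned by the words without letters from $I$. Indeed, fix letters $s_1,\ldots,s_r\ne v_1$ and identify $v_1^{i_0}s_1v_1^{i_1}\cdots s_rv_1^{i_r}$ with $X_0^{i_0}\cdots X_r^{i_r}$. Then $\varepsilon_I$ becomes multiplication by $\sum_{s_i\in I}(X_{i-1}-X_i)$, and this is nonzero unless the sum is empty.

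We have $d_\sigma=\varepsilon_{\{v_2,v_3,\ldots\}}$ and
\begin{equation}\label{eq:commutator}
[\xi,\sigma]\one=dv_1+[v_1,c]-d_\sigma c=dv_1+\varepsilon_{\{v_0\}}c .
\end{equation}
If $\xi\in\m$, we apply $\partial$, which commutes with $d$ and with $\varepsilon_{\{v_0\}}$. We get $\varepsilon_{\{v_0\}}\partial c=0$, so $\partial c\in\A^\circ$. If $c$ is split, then $\partial c\in\A^\circ$ is clear. In both cases $p-c\in\A^\circ[t]$, and \eqref{eq:recursion} gives
\[
dv_k=[\varphi,v_k]+d^\circ v_k,\qquad k\ge1,\quad\varphi=c-c^\circ .
\]
Thus \eqref{eq:commutator} becomes $[\xi,\sigma]\one=d^\circ v_1-d_\sigma\varphi$. The first term lies in $\A^\circ$ and the second in $(v_0)$. If $\xi\in\m$, both vanish, so $c$ is split. If $c$ is split, then $[\xi,\sigma]\one=[\kappa^\circ,v_1]$. This vanishes modulo $(v_2,v_3,\ldots)$, so $[\xi,\sigma]=0$ by Lemma \ref{lem:faithful}. The remaining claims follow from the formula for $dv_k$.
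\end{proof}

Recall that the Ihara bracket is $\{\varphi,\varphi'\}=D_\varphi\varphi'-D_{\varphi'}\varphi+[\varphi,\varphi']$, where the derivation $D_\varphi$ is given by $D_\varphi v_0=0$ and $D_\varphi v_1=[v_1,\varphi]$.

\begin{Corollary}\label{cor:ihara}
The map $\xi\mapsto-\varphi$ embeds $\m$ into $\operatorname{Lie}(v_0,v_1)$ equipped with the Ihara bracket.
\end{Corollary}

\begin{proof}
It is a morphism by \eqref{eq:tensor}, since $d=-D_\varphi$ on $\C\langle v_0,v_1\rangle$. If $\varphi=0$, then \eqref{eq:swap} shows that $c$ is a multiple of $v_1^n$. As $c$ is primitive, it vanishes.
\end{proof}

\subsection{An identity of $q$-series}

The next identity comes from exchanging two linear factors of a matrix polynomial, which is the standard construction of a Yang--Baxter map \cite{Ves03}. Recursions in an auxiliary parameter are also the source of the relations in \cite{HMW26} and \cite{Hir26a}.

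We work in $\Q\langle\langle y_1,y_2,y_3\rangle\rangle$, where the $y_i$ have degree one. We write $\Psi(u_0;u_1,u_2,\ldots)$ for the result of substituting $v_k\mapsto u_k$ in $\Psi$, with omitted arguments equal to zero, and ${}^{\mathrm{op}}$ for the reversal of words. Put $A_i(s)=1+y_iE_1(s)$ for $i=2,3$. The equation
\[
(1-\lambda)\eta=[y_3,y_2]+\eta y_2-\lambda y_3\eta-\lambda\eta^2
\]
has a unique solution $\eta$ without constant term. By induction, its component of degree $j$ is a rational function of $\lambda$ which vanishes at $\infty$ and whose only pole is at $1$, of order $\le j-1$. Let $\rho_\lambda$ and $\chi$ be the automorphisms which fix $y_1$ and satisfy
\[
\rho_\lambda(y_2)=y_2-\lambda\eta,\quad\rho_\lambda(y_3)=y_3+\eta,\qquad\chi(y_2)=y_2,\quad\chi(y_3)=e^{-y_1}y_3e^{y_1}.
\]
After clearing denominators, the equation for $\eta$ is equivalent to
\begin{equation}\label{eq:YB}
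A_2(s)A_3(\lambda s)=\rho_\lambda\big(A_3(\lambda s)A_2(s)\big).
\end{equation}
Define operators by $\mathcal T(\lambda)u=\chi^{-1}\big(\rho_\lambda^{-1}(u)A_3(\lambda)\big)$. By the bound for the poles of $\eta$ we can write
\[
\mathcal T(\lambda)=e^{-T_0}\Big(1+\sum_{k\ge1}T_kE_k(\lambda)\Big),
\]
where $T_0$ raises the degree by at least $1$ and $T_k$ by at least $k$. The $T_k$ with $k\ge1$ do not involve $\chi$, so they preserve $\Q\langle\langle y_2,y_3\rangle\rangle$.

\begin{Proposition}\label{prop:identity}
We have
\[
\Psi(y_1;\,y_2+y_3-y_2y_3,\ y_2y_3)=\Psi^{\mathrm{op}}(T_0;T_1,T_2,\ldots)\,\Psi(y_1;y_2).
\]
\end{Proposition}

\begin{proof}
For $N\ge0$ put
\[
\Gamma_N=\lim_{M\to\infty}e^{My_1}\prod_{m=M}^{1}\Big(A_2(q^m)A_3(q^{m+N})e^{-y_1}\Big),
\]
where $m$ decreases from left to right and limits are $q$-adic. Since $E_1^2=E_2-E_1$, the left hand side of the claim is $\Gamma_0$. Moreover $\Gamma_N\to\Psi(y_1;y_2)$ for $N\to\infty$. Let $N\ge1$ and $\lambda=q^N$. We apply \eqref{eq:YB} to each factor and regroup:
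\begin{align*}
\rho_\lambda^{-1}(\Gamma_N)A_3(\lambda)&=\lim_{M\to\infty}e^{My_1}A_3(q^{M+N})\prod_{m=M}^{1}\Big(A_2(q^m)e^{-y_1}A_3(q^{m+N-1})\Big)\\
&=\chi(\Gamma_{N-1}).
\end{align*}
Hence $\Gamma_{N-1}=\mathcal T(q^N)\Gamma_N$. The automorphism $\mathcal T(0)=e^{-T_0}$ fixes $y_1$ and $y_2$. Therefore
\[
\Gamma_0=\lim_{N\to\infty}\mathcal T(q)\mathcal T(q^2)\cdots\mathcal T(q^N)e^{NT_0}\,\Psi(y_1;y_2).
\]
The product of operators is the reversal of the product defining $\Psi$.
\end{proof}

Let $\overline T_k$ be the component of $T_k$ which raises the degree by exactly the weight of $v_k$. The term of degree two in $\eta$ is $[y_3,y_2](1+E_1(\lambda))$. So $\overline T_0$ is a derivation, and $\overline T_1u=\delta u+uy_3$ with a derivation $\delta$, where
\begin{equation}\label{eq:leading}
\begin{aligned}
\overline T_0y_1&=0,&\overline T_0y_2&=0,&\overline T_0y_3&=[y_3,y_1+y_2],\\
\delta y_1&=0,&\delta y_2&=[y_3,y_2],&\delta y_3&=[y_2,y_3].
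\end{aligned}
\end{equation}

\subsection{The pentagon equation}

Let $\mathfrak t_4$ be the Lie algebra with generators $t_{ij}=t_{ji}$, $1\le i\ne j\le4$, and relations $[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. The elements $t_{14},t_{24},t_{34}$ generate a free Lie subalgebra. With the strands in the order $1,4,2,3$, Drinfeld's pentagon equation \cite{Dri90} reads
\begin{multline}\label{eq:pentagon}
\varphi(t_{14},t_{24}+t_{34})+\varphi(t_{12}+t_{24},t_{23})\\
=\varphi(t_{24},t_{23})+\varphi(t_{12}+t_{14},t_{23}+t_{34})+\varphi(t_{14},t_{24}).
\end{multline}

\begin{Proposition}\label{prop:pentagon}
For $\xi\in\m_n$, the Lie polynomial $\varphi$ satisfies \eqref{eq:pentagon}.
\end{Proposition}

\begin{proof}
The element $c=\varphi+c^\circ$ is a linear functional on $\Fil_n\Zq$. It vanishes on $\Fil_{n-1}\Zq$ and, being primitive, on $\Fil_i\Zq\cdot\Fil_{n-i}\Zq$ for $0<i<n$. Applying it to the component of degree $n$ in Proposition \ref{prop:identity} gives
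\[
c(y_1;y_2+y_3,y_2y_3)=c(y_1;y_2)+c^{\mathrm{op}}(\overline T_0;\overline T_1,\overline T_2,\ldots)\one .
\]
All contributions of $c^\circ$ lie in $\C\langle y_2,y_3\rangle$. Since $\varphi^{\mathrm{op}}(v_0,v_1)=-\varphi(-v_0,-v_1)$, we get
\[
\Pi:=\varphi(y_1,y_2+y_3)-\varphi(y_1,y_2)+\varphi(-\overline T_0,-\overline T_1)\one\in\C\langle y_2,y_3\rangle .
\]
Put $y_i=t_{i4}$ and $\omega=t_{12}+t_{14}+t_{24}$. In $\U(\mathfrak t_4)$ the formulas \eqref{eq:leading} become
\[
-\overline T_0u=\omega u-u\omega,\qquad-\overline T_1u=t_{23}u-u(t_{23}+t_{34}).
\]
Left and right multiplications commute, and $\varphi$ is a Lie polynomial of degree $\ge2$. Hence
\begin{align*}
\varphi(-\overline T_0,-\overline T_1)\one&=\varphi(\omega,t_{23})-\varphi(\omega,t_{23}+t_{34})\\
&=\varphi(t_{12}+t_{24},t_{23})-\varphi(t_{12}+t_{14},t_{23}+t_{34}).
\end{align*}
In the last step we dropped $t_{14}$ and $t_{24}$ respectively, each of which commutes with both arguments. Since $\Pi$ is a polynomial in $t_{24}$ and $t_{34}$, it is fixed by the endomorphism of $\mathfrak t_4$ which sends all $t_{1j}$ to zero and fixes the other generators. So $\Pi=\varphi(t_{24},t_{23})$, and this is \eqref{eq:pentagon}.
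\end{proof}

\subsection{The limit $q\to1$}

It remains to produce elements of $\m$. We follow Drinfeld \cite{Dri90}, who compared the KZ associator with its image under $(-1)^W$. The limit in the next lemma is studied in detail in \cite{BvI24}.

Let $\mathcal S$ be the set of grouplike elements in the completion of $R^\vee$ which have the form $\Phi_1\Phi_2$, with $\Phi_1\in\C\langle\langle v_0,v_1\rangle\rangle$ and $\Phi_2$ in the completion of $\A^\circ$. We may always normalize $\Phi_1^\circ=1$.

\begin{Lemma}\label{lem:limit}
There is a $\Phi\in\mathcal S$ with $(\Phi\mid v_k)=\zeta(k)$ for all $k\ge2$.
\end{Lemma}

\begin{proof}
Let $q=e^{-h}$ with $h\to0^+$, and let $N=\lfloor h^{-1/2}\rfloor$. All estimates are coefficientwise. The series $h^W\Psi$ is the ordered product of the factors
\[
1+\sum_{k\ge1}h^kE_k(e^{-mh})\,e^{mh\ad(v_0)}v_k,\qquad m\ge1,
\]
and all partial products are bounded by powers of $|\log h|$.

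For $m\le N$ the factor is $1+\sum v_km^{-k}+O(h)$. So the product of these factors is $N^{v_1}\Phi_2+O(h^{1/3})$, where $\Phi_2$ is independent of $h$, does not involve $v_0$, and satisfies $(\Phi_2\mid v_k)=\zeta(k)$ for $k\ge2$. For $m>N$ the factor agrees up to $O(m^{-2})$ with the parallel transport from $(m-1)h$ to $mh$ of the equation
\[
\frac{dY}{ds}=\frac{e^{s\ad(v_0)}v_1}{e^s-1}\,Y .
\]
So the product of these factors is $\Phi_1(Nh)^{-v_1}+O(h^{1/3})$, with a constant $\Phi_1\in\C\langle\langle v_0,v_1\rangle\rangle$. Altogether
\[
h^W\Psi=\Phi_1h^{-v_1}\Phi_2+O(h^{1/4}).
\]
A homogeneous form $r$ of weight $n$ which vanishes on $R^\vee$ satisfies $r(\Psi)\in\Fil_{n-1}\Zq\otimes\C$, hence $r(h^W\Psi)\to0$. Similarly, $h^W\Psi$ is grouplike for $\Delta_*$ up to an error which tends to $0$. The coefficients of $\Phi_1h^{-v_1}\Phi_2$ are polynomials in $\log h$, so they satisfy these conditions exactly. We take $\Phi=\Phi_1\Phi_2$.
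\end{proof}

\begin{Theorem}\label{thm:centralizer}
The centralizer of $\sigma$ in $\g$ is $\C\sigma\oplus\m$, and $\xi\mapsto-\varphi$ is an isomorphism of graded Lie algebras $\m\to\grt$. For each odd $k\ge3$ there is an element $\sigma_k\in\m_k$ with $(\sigma_k\one\mid v_k)=1$, and these elements generate $\m$ freely.
\end{Theorem}

\begin{proof}
By Corollary \ref{cor:ihara}, Proposition \ref{prop:pentagon} and (T2), the map is an embedding into $\grt$.

For $\xi\in\z$ the operator $\exp\xi$ preserves $\mathcal S$. For $\xi\in\m$ this follows from \eqref{eq:tensor}, and for $\sigma$ from $\sigma(\Phi_1\Phi_2)=\Phi_1v_1\Phi_2$. It also preserves the values of an element of $\mathcal S$ on $\mathcal M$ and, by \eqref{eq:depthone}, its coefficient of $v_2$. Let $\Phi$ be as in Lemma \ref{lem:limit}, and put $\Phi^-=(-1)^W\Phi\in\mathcal S$. These two series agree in even weights. We construct $\eta_n\in\z_n$ inductively, such that
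\[
\Phi^-\equiv\exp(\eta_n)\cdots\exp(\eta_1)\Phi\quad\text{in weights }\le n .
\]
Given $\eta_1,\ldots,\eta_{n-1}$, let $c$ be the component of weight $n$ of $\Phi^--\exp(\eta_{n-1})\cdots\exp(\eta_1)\Phi$. As the first difference between two elements of $\mathcal S$, it is primitive and split. It vanishes on $\mathcal M$, so $c=\eta_n\one$ with $\eta_n\in\g_n$ by Proposition \ref{prop:torsor}. For $n\ge3$ we have $\eta_n\in\z$ by Lemma \ref{lem:split}. For $n=1$ this is clear, and $\eta_2=0$ because $(c\mid v_2)=0$.

For odd $k\ge3$, formula \eqref{eq:depthone} now gives $(\eta_k\one\mid v_k)=-2\zeta(k)\ne0$. Rescaling $\eta_k$, we obtain $\sigma_k$. By \eqref{eq:swap} its image in $\grt$ has a nonzero term of degree one in $v_1$. An Ihara bracket of two elements of $\grt$ has no such term. So by (T4) the images of the $\sigma_k$ are free generators of $\grt$.
\end{proof}

\section{Dimensions}\label{sec:dimensions}

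\subsection{The Hilbert series}

Recall that $\n$ is the ideal generated by $\sigma$ and that $\h=\g/\n$. Since $\z\cap\n=\C\sigma$, we can view $\m$ as a subalgebra of $\h$. The ideal $\n$ acts trivially on $\A/(v_0,v_1)$. So $\mathfrak e$ is a quotient of $\h$, and $R^O\subset R^\n$.

For a graded Lie algebra $\mathfrak a$, let $U_{\mathfrak a}(x)$ be the Hilbert series of $\U(\mathfrak a)$. Put $M(x)=1/((1-x^4)(1-x^6))$. By Proposition \ref{prop:torsor} and Theorem \ref{thm:centralizer},
\begin{equation}\label{eq:series}
H=MU_\g,\qquad H^\n=MU_\h,\qquad H^O=MU_{\mathfrak e},\qquad U_\m=\frac{1-x^2}{1-x^2-x^3}.
\end{equation}

\begin{Theorem}\label{thm:main}
The Lie algebra $\n$ is free, and $\n/[\n,\n]\cong\U(\h)\otimes_{\U(\m)}\C\sigma$. We have
\[
\frac1{H(x)}=\frac1{H^\n(x)}-x(1+x^2)(1-x^6)(1-x^2-x^3).
\]
\end{Theorem}

\begin{proof}
The first sentence follows from Theorem \ref{thm:kurosh} and Corollary \ref{cor:assumptions}. It gives
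\begin{equation}\label{eq:Ug}
U_\g=U_\h U_\n=\frac{U_\h}{1-xU_\h/U_\m}.
\end{equation}
By \eqref{eq:series} we obtain $1/H=1/H^\n-x/(MU_\m)$, which is the claimed formula.
\end{proof}

\begin{Corollary}\label{cor:homology}
For the homology with trivial coefficients we have
\[
H_1(\g)\cong H_1(\h)\oplus\C\sigma,\qquad H_2(\g)\cong H_2(\h)\oplus\bigoplus_{k\ge3\text{ odd}}\C\,\sigma\wedge\sigma_k,
\]
and $H_i(\g)\cong H_i(\h)$ for $i\ge3$.
\end{Corollary}

\begin{proof}
The Hochschild--Serre spectral sequence has two rows. The lower row is $H_*(\h)$. By Shapiro's lemma the upper row is $H_*(\m)\otimes\C\sigma$, which is spanned by the cycles $\sigma$ and $\sigma\wedge\sigma_k$. By \eqref{eq:depthone}, the elements $\sigma$ and $\sigma_k$ are linearly independent in $H_1(\g)$. So the cycles have independent images in $\bigwedge H_1(\g)$, and the spectral sequence degenerates.
\end{proof}

\begin{Theorem}\label{thm:comparison}
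We have the coefficientwise inequality
\begin{equation}\label{eq:inequality}
H(x)\ge\Big(\frac1{H^O(x)}-x(1+x^2)(1-x^6)(1-x^2-x^3)\Big)^{-1},
\end{equation}
with equality if and only if $R^\n=R^O$. In particular, \eqref{eq:O} implies that the right hand side of \eqref{eq:BK} is a lower bound for $H(x)$ in every weight. Conjecture \eqref{eq:BK} holds if and only if $H^\n(x)$ equals the right hand side of \eqref{eq:O}.
\end{Theorem}

\begin{proof}
We first show that $\m\to\mathfrak e$ is injective. If $\xi$ lies in the kernel, then by \eqref{eq:swap} the coefficients of $\varphi$ vanish on all words in $v_1v_0$ and $v_1v_0^2$. By (T4), $\varphi$ is motivic. By (T3), each of its coefficients is a linear combination of these ones. So $\varphi=0$.

It follows that $U_{\mathfrak e}/U_\m$ has nonnegative coefficients. We have $U_\h=U_{\mathfrak e}U_{\mathfrak k}$, where $\mathfrak k$ is the kernel of $\h\to\mathfrak e$. Hence \eqref{eq:Ug} gives
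\[
U_\g\ge\frac{U_{\mathfrak e}}{1-xU_{\mathfrak e}/U_\m},
\]
with equality if and only if $\mathfrak k=0$. This is \eqref{eq:inequality}. The other claims follow from Theorem \ref{thm:main}, because
\[
x(1+x^2)(1-x^6)(1-x^2-x^3)=x-x^4-x^5-x^6-x^7+x^{10}+x^{11}+x^{12}
\]
is the denominator in \eqref{eq:O} minus the denominator in \eqref{eq:BK}.
\end{proof}

\subsection{An unconditional lower bound}

We estimate $U_\h$ by leading terms modulo $2$, a method introduced for motivic periods by Deligne \cite{Del10} and used by Brown \cite{Bro12}.

\begin{Proposition}\label{prop:mod2}
Put $D(x)=1-x^2-x^3-x^5-x^7-x^9+x^{10}+x^{12}$. Then $U_\h\ge U_{\mathfrak e}\ge1/D$ coefficientwise.
\end{Proposition}

\begin{proof}
Let $k\in\{2,3,5,7,9\}$. On $\A/(v_0,v_1)=\C\langle v_2,v_3,\ldots\rangle$ the operator $\sigma_k$ raises the depth. By \eqref{eq:recursion}, its component which raises the depth by exactly one is $e_ku=d_ku+uv_k$, where $d_k$ is the derivation
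\[
d_kv_l=\sum_{j=0}^{k-2}(-1)^j\binom{k-1}{j}[v_{k-j},v_{l+j}].
\]
These operators have integer coefficients. It suffices to show that the $\mathbb F_2$-span of the elements $e_{k_1}\cdots e_{k_r}\one$ has Hilbert series at least $1/D$.

Modulo $2$ we have $e_k=L_{v_k}$ for $k=2,3,5,9$, and
\[
d_7v_l=[v_7,v_l]+[v_5,v_{l+2}]+[v_3,v_{l+4}],\qquad[e_7,L_w]=L_{d_7w}.
\]
So the span contains all products
\begin{equation}\label{eq:products}
w_1\cdots w_r\,(e_7^m\one),\qquad r,m\ge0,\quad w_i\in\{v_3,\ v_5,\ d_7^nv_2,\ d_7^nv_9\mid n\ge0\}.
\end{equation}
We order the letters by $v_3<v_5<v_7<\cdots<v_2<v_4<\cdots$, and words of equal length lexicographically. An application of $d_7$ raises an index by at most $4$, and it does so only through the term $[v_3,v_{l+4}]$. Hence the largest words in $d_7^nv_2$, $d_7^nv_9$ and $e_7^{n+1}\one$ are
\[
v_{4n+2}\,v_3^n,\qquad v_{4n+9}\,v_3^n,\qquad v_{4n+7}\,v_3^n .
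\]
These words, together with $v_3$ and $v_5$, have pairwise distinct first letters. So the products \eqref{eq:products} have pairwise distinct largest words and are linearly independent. Their generating series is
\[
\frac1{1-x^7}\Big(1-x^3-x^5-\frac{x^2+x^9}{1-x^7}\Big)^{-1}=\frac1{D(x)}.\qedhere
\]
\end{proof}

\begin{Theorem}\label{thm:growth}
There is a constant $C>0$ such that $\dim_\Q\gr_k\Zq\ge C\cdot1.76^k$ for all $k\ge0$.
\end{Theorem}

\begin{proof}
Let $N(x)=xU_\h/U_\m$ be the Hilbert series of $\n/[\n,\n]$, and let $x_0=1/1.76$. The series $1/D$ and $U_\m$ converge at $x_0$, and
\[
D(x_0)=0.4138\ldots,\qquad\frac{x_0}{U_\m(x_0)}=x_0-\frac{x_0^4}{1-x_0^2}=0.4142\ldots
\]
By Proposition \ref{prop:mod2} we get $1<N(x_0)\le\infty$. Choose a truncation $N_0=x+\cdots$ of $N$, of degree $r$, with $N_0(x_0)>1$. The coefficients $a_k$ of $1/(1-N_0)$ are positive. Their linear recursion shows by induction that $a_kx_0^k\ge\min_{i<r}a_ix_0^i$ for all $k$. By \eqref{eq:series} and \eqref{eq:Ug} we have $\dim\gr_k\Zq\ge a_k$.
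\end{proof}

\appendix

\section{A difference equation}\label{app:difference}

Let $\re\tau>0$ and $\Sigma=\{z\mid-\re\tau<\re z<1\}$. We call an $\Ah$-valued function \emph{moderate} if each of its coefficients is holomorphic on $\Sigma$ and grows at most polynomially in closed substrips. By a moderate solution of \eqref{eq:difference} we mean a moderate function which satisfies the equation for $0<\re z<1$. The equation then continues it meromorphically to $\C$.

\begin{Lemma}\label{lem:difference}
\begin{itemize}
\item[(i)] There are moderate solutions $F$ and $F_-$ of \eqref{eq:difference}, holomorphic in $\tau$, such that $F(z)e^{-zv_0/\tau}-1$ decays exponentially as $\im z\to\infty$, and $F_-(z)e^{-z\ell/\tau}-1$ decays exponentially as $\im z\to-\infty$.
\item[(ii)] Every moderate solution has the form $KF$ with a constant $K$. The same holds for the equation with $B\otimes B$ in place of $B$, with $F\otimes F$ in place of $F$.
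\item[(iii)] Each coefficient of the Taylor expansions of $F$ at $z=0$ and at $z=1-\tau$ grows at most polynomially in $|\tau|$ for $\re\tau\ge1$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) For $f(z)=F(z)e^{-zv_0/\tau}$ the equation reads
\[
f(z-\tau)=f(z)\cdot e^{(z/\tau)\ad(v_0)}A(\e(z)).
\]
We put $(f\mid\one)=1$ and proceed by induction on the weight. A coefficient $f_w=(f\mid w)$ has to satisfy $f_w(z-\tau)-f_w(z)=g(z)$. Here $g$ is a finite linear combination of products of earlier coefficients with functions $(z/\tau)^lE_k(\e(z))$. So $g$ is holomorphic for $0<\re z<1$, decays exponentially as $\im z\to\infty$, and grows at most polynomially as $\im z\to-\infty$. Put
\[
f_w(z)=\frac1\tau\int_{b-i\infty}^{b+i\infty}\frac{g(s)\,ds}{1-\e((s-z)/\tau)},\qquad0<b<1,\quad b-\re\tau<\re z<b .
\]
The kernel is bounded for $\im(s-z)\to\infty$. It decays exponentially for $\im(s-z)\to-\infty$, because $\re(1/\tau)>0$. By Cauchy's theorem the integrals for different $b$ fit together to a function on $\Sigma$, which is holomorphic in $z$ and $\tau$ and of polynomial growth. The residue at $s=z$ gives the required difference equation. Splitting the integral at $\im s=\frac12\im z$ shows the exponential decay for $\im z\to\infty$.

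The function $F_-$ is constructed in the same way, starting from $B(z)e^{\ell}$, with the kernel $(1-\e((s-z)/\tau))^{-1}-1$ and the two directions exchanged.

(ii) If $F_1$ is a moderate solution, then $F_1F^{-1}$ is entire, has period $\tau$, and grows at most polynomially. So it is constant.

(iii) Let $\re\tau\ge1$, so that $\re(1/\tau)\ge|\tau|^{-2}$. If $\epsilon\le|\re(s-z)|\le1-\epsilon$, then $(s-z)/\tau$ has distance at least $\epsilon/|\tau|$ from $\mathbb Z$. Hence
\[
\big|1-\e((s-z)/\tau)\big|^{-1}\le C_\epsilon\,|\tau|\,\min\big(1,\ e^{2\pi\im(s-z)/|\tau|^2}\big).
\]
The kernel is unchanged under $z\mapsto z-\tau$. By induction on the weight, we obtain bounds of the form $C|\tau|^n(1+|z|)^n$ for $f_w(z)$ on closed substrips of $-1<\re z<1$, and for $f_w(z-\tau)$ on closed substrips of $0<\re z<2$. Cauchy's estimates give the claim.
\end{proof}

\addcontentsline{toc}{section}{References}
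\begin{thebibliography}{BKaw26}

\bibitem[BB26]{BB26} H.~Bachmann and A.~Burmester, \emph{A coproduct for multiple Eisenstein series}, 2026, arXiv:2612.10662.

\bibitem[BC13]{BC13} S.~Bettin and B.~Conrey, \emph{Period functions and cotangent sums}, Algebra Number Theory \textbf{7} (2013), 215--242.

\bibitem[BK20]{BK20} H.~Bachmann and U.~K\"uhn, \emph{A dimension conjecture for $q$-analogues of multiple zeta values}, Periods in quantum field theory and arithmetic, Springer Proc. Math. Stat. \textbf{314}, 2020, 237--258.

\bibitem[BKan26]{BKan26} H.~Bachmann and H.~Kanno, \emph{The $\mathfrak{sl}_2$-algebra structure of multiple Eisenstein series}, 2026, arXiv:2609.03777.

\bibitem[BKaw26]{BKaw26} H.~Bachmann and H.~Kawamura, \emph{Lie algebras for multiple Eisenstein series and multiple $q$-zeta values}, 2026, arXiv:2609.29574.

\bibitem[BKS26]{BKS26} A.~Burmester, U.~K\"uhn, and L.~Schneps, \emph{Moulds, bimoulds, and some Lie algebras}, 2026, arXiv:2609.25168.

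\bibitem[Bro12]{Bro12} F.~Brown, \emph{Mixed Tate motives over $\mathbb Z$}, Ann. of Math. \textbf{175} (2012), 949--976.

\bibitem[BuK25]{BuK25} A.~Burmester and U.~K\"uhn, \emph{On post-Lie structures for free Lie algebras}, 2025, arXiv:2504.19661.

\bibitem[BvI24]{BvI24} H.~Bachmann and J.-W.~van Ittersum, \emph{Partitions, multiple zeta values and the $q$-bracket}, Selecta Math. \textbf{30} (2024).

\bibitem[Del10]{Del10} P.~Deligne, \emph{Le groupe fondamental unipotent motivique de $\mathbb G_m-\mu_N$, pour $N=2,3,4,6$ ou $8$}, Publ. Math. IH\'ES \textbf{112} (2010), 101--141.

\bibitem[Dri90]{Dri90} V.~G.~Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\operatorname{Gal}(\overline{\Q}/\Q)$}, Algebra i Analiz \textbf{2} (1990), no.~4, 149--181.

\bibitem[Fad95]{Fad95} L.~D.~Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. \textbf{34} (1995), 249--254.

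\bibitem[Fur10]{Fur10} H.~Furusho, \emph{Pentagon and hexagon equations}, Ann. of Math. \textbf{171} (2010), 545--556.

\bibitem[Har87]{Har87} D.~Haran, \emph{On closed subgroups of free products of profinite groups}, Proc. London Math. Soc. \textbf{55} (1987), 266--298.

\bibitem[Hir26a]{Hir26a} M.~Hirose, \emph{Confluence relations for $q$-analogues of multiple zeta values}, 2026, arXiv:2609.01458.

\bibitem[Hir26b]{Hir26b} M.~Hirose, \emph{Confluence relations, Hoffman basis over $\mathbb Z_{(2)}$, and the Deligne--Drinfeld conjecture}, 2026, arXiv:2610.23719.

\bibitem[HMW26]{HMW26} M.~Hirose, T.~Maesaka, and T.~Watanabe, \emph{A unified proof of conjectures on the spaces of multiple $q$-zeta values}, 2026, arXiv:2605.28584.

\bibitem[LZ01]{LZ01} J.~Lewis and D.~Zagier, \emph{Period functions for Maass wave forms. I}, Ann. of Math. \textbf{153} (2001), 191--258.

\bibitem[Mel90]{Mel90} O.~V.~Mel'nikov, \emph{Subgroups and homology of free products of profinite groups}, Math. USSR Izv. \textbf{34} (1990), 97--119.

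\bibitem[MM65]{MM65} J.~W.~Milnor and J.~C.~Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965), 211--264.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The Deligne--Drinfeld conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[Oko14]{Oko14} A.~Okounkov, \emph{Hilbert schemes and multiple $q$-zeta values}, Funct. Anal. Appl. \textbf{48} (2014), 138--144.

\bibitem[Reu93]{Reu93} C.~Reutenauer, \emph{Free Lie algebras}, Oxford University Press, 1993.

\bibitem[Ves03]{Ves03} A.~P.~Veselov, \emph{Yang--Baxter maps and integrable dynamics}, Phys. Lett. A \textbf{314} (2003), 214--221.

\bibitem[Wil26]{Wil26} T.~Willwacher, \emph{The Deligne--Drinfeld conjecture after OpenAI}, 2026, arXiv:2610.15592.

\end{thebibliography}

\end{document}
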